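\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cory}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
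\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\tr}{tr}

\title{The complexity of a core block of an Ariki--Koike algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We attach to each core block of an Ariki--Koike algebra a variety of ideals in $\F[[x,y]]$, defined by conditions on the Jordan types of $x$ and $y$. We prove that the cohomological variety of the block admits a finite surjection onto this variety. This determines the complexity of every core block, and of every cyclotomic quiver Hecke algebra of finite type $A$, in all characteristics. The complexity is at most the weight and, unlike the weight, it can depend on the characteristic.
\end{abstract}

\section{Introduction}

The weight of a block of a symmetric group is defined by counting rim hooks, but it has a homological meaning: it is the largest complexity of a module in the block \cite{HN}. Behind this lies Quillen's description of the spectrum of a cohomology ring \cite{Q}. There is a parallel theory of varieties for Iwahori--Hecke algebras of type $A$ in characteristic zero, and for those algebras of types $B$ and $D$ which can be reduced to type $A$ \cite{BEM,Li,NX}.

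Fayers \cite{F1} defined the weight of a block of an Ariki--Koike algebra as a measure of how complicated the block is. He then singled out the \emph{core blocks} \cite{F2}, and computed their weights in terms of the action of the affine Weyl group on hubs \cite{F3}. Core blocks are simple algebras at level one, but at higher levels they form a large class: when the parameter $q$ is not a root of unity every block is a core block, so the class contains all cyclotomic quiver Hecke algebras of finite type $A$. The representation type of these blocks is known \cite{ASW,LQ}. We know of no general description, even a conjectural one, of their varieties or their complexities.

In this paper we find such a description in the punctual Hilbert scheme of the plane. Fayers's results attach to a core block $B$ two partitions $b\trianglelefteq f$. Let $\cX(B)$ be the variety of ideals $I\subseteq\F[[x,y]]$ such that, on the quotient by $I$, the Jordan type of $x$ is the conjugate of $b$ and the Jordan type of $y$ is dominated by $f$. Our main result (Theorem \ref{main}) is that the spectrum of the even Hochschild cohomology ring of $B$ maps finitely onto $\cX(B)$. In particular,
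\[\text{the complexity of $B$ equals }\dim\cX(B).\]
We deduce that the complexity is at most the weight, with equality at level two. We also exhibit a block whose complexity is $7$ in characteristic $2$ and $6$ in every other characteristic, so that no purely combinatorial invariant of a block can give its complexity over all fields.

The proof realises modules as matrix factorisations of a central element $W$ in half of a double affine Hecke algebra. This is modelled on the theory of commutative complete intersections \cite{Ei,Or,BW}. It leads to the critical points of $W$ on the Calogero--Moser spaces of Etingof--Ginzburg and Oblomkov \cite{EG,Ob}, and we identify these critical points with ideals. Section \ref{quad} contains the linear algebra, Section \ref{daha} the facts about the double affine Hecke algebra, and Section \ref{fact} the homological algebra. We combine them in Section \ref{last}. Two questions are left open: we do not decide whether our finite surjection is a bijection, and we do not treat non-core blocks.

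\section{Background and notation}

\subsection{Blocks, hubs and weights}

Throughout, $\F$ is an algebraically closed field of any characteristic. We write $\la'$ for the conjugate of a partition $\la$, and $\trianglelefteq$ for the dominance order. Fix $q\in\F\setminus\{0,1\}$ of multiplicative order $e\le\infty$, and a square root of $q$. The affine Hecke algebra $R=R_n$ is generated by $T_1,\dots,T_{n-1}$ and commuting units $X_1,\dots,X_n$, subject to the braid relations and
\[(T_k-q^{1/2})(T_k+q^{-1/2})=0,\qquad T_kX_kT_k=X_{k+1},\qquad T_kX_l=X_lT_k\quad(l\ne k,k+1).\]
The $T_k$ generate the finite Hecke algebra $R^{\rm fin}$. Given $a_1,\dots,a_r\in\bbz/e\bbz$ (read as $\bbz$ if $e=\infty$), put $P(t)=\prod_k(t-q^{a_k})$. The \emph{Ariki--Koike algebra} is the self-injective algebra $\cH_n=R/RP(X_1)R$.

By \cite{LM}, a block of $\cH_n$ is determined by its \emph{content} $c=(c_l)_{l\in\bbz/e\bbz}$, where $c_l$ is the number of times $q^l$ occurs in a simultaneous eigenvalue of $(X_1,\dots,X_n)$. Put $\Lambda_l=|\{k\mid a_k=l\}|$. The \emph{hub} and \emph{weight} of the block are given by
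\[\theta_l=2c_l-c_{l-1}-c_{l+1}-\Lambda_l,\qquad w=\sum_l\Lambda_lc_l-\tfrac12\sum_l(c_l-c_{l-1})^2.\]
The hub is \emph{negative} if $\theta_l\le0$ for all $l$. A \emph{core block} is a block of least weight among those with its hub. We use the following known results.

\begin{itemize}
\item[(B1)] \cite{BK} The block of content $c$ is isomorphic to a cyclotomic quiver Hecke algebra for the quiver with vertices $\bbz/e\bbz$ and arrows $l\to l+1$. The presentation of this algebra is defined over $\bbz$. It involves only the full subquiver on $\{l\mid c_l\neq0\}$, and the numbers $c_l,\Lambda_l$ at these vertices.
\item[(B2)] \cite{CR} Blocks in the same orbit of the affine Weyl group are derived equivalent. If $M$ lies in a block with $\theta_l<0$, then $M$ is a summand of the restriction of a module in the block obtained by increasing $c_l$ by one.
\item[(B3)] \cite[\S3.2, \S4.1, \S4.3]{F3} The orbit of a core block contains a unique block with negative hub. This is a core block of the same weight, and its content has $c_k=0$ for some $k$.
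\end{itemize}

\subsection{Complexity and varieties}\label{var}

The \emph{complexity} of a finite-dimensional module is the least $s\ge0$ such that the $m$th term of its minimal projective resolution has dimension $O(m^{s-1})$. For a block $B$, let $\cx(B)$ be the largest complexity of a $B$-module. Let $V(B)$ be the maximal spectrum of the even Hochschild cohomology ring $\HH^{\rm ev}(B)$, with the $\Gm$-action for which $\HH^{2m}$ has weight $m$.

The block \emph{satisfies} (Fg) if $\HH^{\rm ev}(B)$ is noetherian and $\Ext^*_B(M,N)$ is finitely generated over it for all finite-dimensional $M,N$. In that case the support of $\Ext^*_B(M,M)$ is a closed cone in $V(B)$ whose dimension is the complexity of $M$, and every non-empty closed cone occurs in this way \cite{EHSST}. Thus $\cx(B)=\dim V(B)$.

Let $S$ be the sum of the simple $B$-modules. Suppose that a finitely generated commutative graded algebra $Z$ maps to $\HH^{\rm ev}(B)$, and that $\Ext^*_B(S,S)$ is finite over $Z$. A bimodule composition series of $B$ then shows that $\HH^*(B)$ is finite over $Z$, with the same support as $\Ext^*_B(S,S)$. In particular (Fg) holds.

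\subsection{The variety attached to a core block}\label{defX}

Let $B$ be a core block, and pass to the block with negative hub in its orbit. If $e<\infty$, choose $k$ with $c_k=0$, and identify $\bbz/e\bbz$ with an interval of $e$ integers whose first member represents $k$. This produces data for $e=\infty$ with negative hub and the same weight, and by (B1) it does not change the quiver Hecke algebra. Finally, translate so that $\Lambda_l=\theta_l=0$ for $l<0$. What follows holds for any of these choices.

Let $b$ and $f$ be the weakly decreasing $r$-tuples in which each integer $l$ occurs $\Lambda_l$ times and $-\theta_l$ times respectively. By \cite[Proposition 3.3 and the proof of Theorem 3.7]{F3}, these are partitions of the same size, $b\trianglelefteq f$, and
\begin{equation}\label{wt}
w(B)=m_1+\dots+m_{r-1},\qquad\text{where } m_l=\sum_{k\le l}(f_k-b_k).
\end{equation}
The formula for the hub gives $c_l=\sum_{1\le k\le l}(b'_k-f'_k)$.

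For partitions $\la,\mu$ of the same size, let $\cJ(\la,\mu)$ be the set of ideals $I$ of $\F[[x,y]]$ such that $x$ and $y$ act on $\F[[x,y]]/I$ with Jordan types $\la$ and $\mu$. Define
\[\cX(B)=\bigcup_{\mu\trianglelefteq f}\cJ(b',\mu).\]
This is a locally closed subset of the punctual Hilbert scheme, which we give the reduced structure. The group $\Gm$ acts on it by rescaling $y$.

\begin{thm}\label{main}
Suppose $B$ is a core block. Then $B$ satisfies \textup{(Fg)}, and there is a finite surjective $\Gm$-equivariant morphism $V(B)\to\cX(B)$. In particular, $\cx(B)=\dim\cX(B)$.
\end{thm}

So each non-zero $B$-module has a support in $\cX(B)$ whose dimension is its complexity, and every non-empty closed cone in $\cX(B)$ is the support of a module.

\begin{eg}
The block of weight $2$ in \cite[Example 3.5]{F3} has $b=(2,1,1,0)$ and $f=(3,1,0,0)$. Here $\cX(B)$ consists of the ideals $(x^3,\,xy+\alpha x^2,\,y^2+\beta x^2)$ with $\alpha,\beta\in\F$, so $\cx(B)=2$.
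\end{eg}

From now until \S\ref{arb} we assume that \emph{$q$ is not a root of unity}, and that $a_1,\dots,a_r\ge0$. The symbol $\hbar$ denotes a variable with $\hbar^2=0$.

\section{Quadruples and ideals}\label{quad}

\subsection{Calogero--Moser spaces}

A \emph{quadruple} of size $n$ on an $n$-dimensional space $V$ consists of $X\in GL(V)$, $Y\in\End V$, $i\in V$ and $j\in V^*$ satisfying
\begin{equation}\label{cm}
Y-qXYX^{-1}=ij.
\end{equation}
A subspace is \emph{invariant} if it is stable under $X$ and $Y$. The quadruple is \emph{simple} if no proper invariant subspace contains $i$ and no non-zero invariant subspace is killed by $j$.

Let $\mathsf F$ be the free algebra $\F\langle X^{\pm1},Y\rangle$. The \emph{moments} of a quadruple are the scalars $jui$ for $u\in\mathsf F$. The subquotient $\mathsf F/\{u\mid j\mathsf Fui=0\}$ of $V$ is a simple quadruple with the same moments, and it is determined by them. We call it the \emph{simple part}. The remaining pieces of $V$ are $V/\mathsf Fi$ and an invariant subspace killed by $j$. On these $Y=qXYX^{-1}$, so $Y$ is nilpotent.

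\begin{lemma}
A quadruple is simple if and only if $Y$ is invertible.
\end{lemma}

\begin{proof}
If $Y$ is invertible then the two remaining pieces vanish. Suppose $\ker Y\ne0$. If $j$ kills $\ker Y$, then $\ker Y$ is invariant by \eqref{cm}. Otherwise \eqref{cm} gives $i\in XYV$, and then $YV\subseteq XYV$. So $YV=XYV$ is a proper invariant subspace containing $i$.
\end{proof}

Thus the simple quadruples on $\F^n$ form an affine variety. The group $GL_n$ acts freely on it, with local slices obtained by choosing a basis of vectors $ui$. Let $\cC_n$ be the quotient. Oblomkov \cite{Ob} showed that $\cC_n$ is smooth and irreducible over $\mathbb C$. We need this in all characteristics; the dimension count below imitates an argument in \cite{MV}.

\begin{lemma}\label{smooth}
The affine variety $\cC_n$ is smooth and irreducible of dimension $2n$. The locus on which $X$ has a given characteristic polynomial has dimension at most $n$.
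\end{lemma}

\begin{proof}
Suppose $\eta\in\End V$ is orthogonal, under the trace form, to the image of the differential of \eqref{cm}. Then $\eta i=0$, $j\eta=0$, $X\eta=q\eta X$, and $\eta$ commutes with $XYX^{-1}$, hence with $Y$. So $\ker\eta$ is invariant and contains $i$, and $\eta=0$. Hence $\cC_n$ is smooth of pure dimension $2n$.

Now let $n\geq1$, and let $\ol\cC$ be the affine quotient of the variety of all quadruples in which $X$ has a given characteristic polynomial. Any quadruple degenerates to the sum of its simple part and one-dimensional pieces with $Y,i,j$ zero. By induction on $n$, the zero set of $\det Y$ in $\ol\cC$ therefore has dimension at most $n-1$. Rescaling $Y$ and $j$ shows that this zero set meets every component of $\ol\cC$. So $\dim\ol\cC\le n$ by the principal ideal theorem.

It follows that each component of $\cC_n$ meets the open set where the eigenvalues of $X$ are distinct and no two have ratio $q$. This set is irreducible, since there we may take $X$ diagonal, and \eqref{cm} determines $Y$ from $X,i,j$.
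\end{proof}

\subsection{Critical points}

For a polynomial $g$ and an operator $A$, define $g_A$ by $g(A+\hbar U)=g(A)+\hbar g_A(U)$. If $A$ is nilpotent we allow $g$ to be a power series. We have $\tr(U'g_A(U))=\tr(Ug_A(U'))$. Consider the function
\[W=\tr(YP(X))=(1-q)^{-1}jP(X)i\]
on $\cC_n$. Put $D=P_X(XY)\in\mathsf F$, and let $\partial$ be the derivation of $\mathsf F$ with $\partial X=XYP(X)$ and $\partial Y=-YD$.

\begin{lemma}\label{stat}
A simple quadruple with $j(\partial u-Du)i=0$ for all $u\in\mathsf F$ is a critical point of $W$.
\end{lemma}

\begin{proof}
The data $(X+\hbar\,\partial X,\,Y+\hbar\,\partial Y,\,i,\,j-\hbar jD)$ and $(X,Y,i,j)$ on $V[\hbar]$ have the same moments. In both, the vector generates $V[\hbar]$ and the covector generates its dual, so both are recovered from their moments. Hence they are conjugate under some $1+\hbar\xi$. This gives
\[YP(X)=X^{-1}\xi X-\xi,\qquad D=\xi-Y^{-1}\xi Y,\qquad \xi i=0,\qquad jY^{-1}\xi=0.\]
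Put $G=XYX^{-1}Y^{-1}=q^{-1}(1-ijY^{-1})$, so that $\xi G=G\xi=q^{-1}\xi$. Denote differentiation along an arbitrary tangent vector by a dot. The last two equations give $\tr(\xi\dot G)=0$. Put $\alpha=\dot XX^{-1}$, $\beta=\dot YY^{-1}$ and $\gamma=\beta+Y\alpha Y^{-1}$. Differentiating $XY=GYX$ gives $\alpha+X\beta X^{-1}=\dot GG^{-1}+G\gamma G^{-1}$. Therefore
\[\dot W=\tr(\beta YP(X)+\alpha D)=\tr\big(\xi(\alpha+X\beta X^{-1}-\gamma)\big)=q\tr(\xi\dot G)=0.\qedhere\]
\end{proof}

\subsection{Lattices and ideals}

A quadruple has \emph{content} $c$ if $X$ has characteristic polynomial $\prod_l(t-q^l)^{c_l}$. Let $\Crit(c)$ be the variety of critical points of $W$ with content $c$; in particular $\Crit(0)$ is a point.

Put $\la_l=|\{k\mid a_k\ge l\}|$ for $l\geq1$, so that $\Lambda_l=\la_l-\la_{l+1}$. Fix $N\ge a_1,\dots,a_r$, and suppose that $c_l=0$ unless $0<l<N$. Put $\cO=\F[[x]]$ and $K=\F((x))$. We regard ideals containing $y^N$ as $\cO$-submodules of $K[y]/(y^N)$.

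\begin{propn}\label{ideals}
Put $\nu_l=\la_l-c_l+c_{l-1}$. There is a bijective morphism $\Crit(c)\to\cJ(\la,\nu')$, where the target is empty if $\nu$ is not a partition. Every ideal containing $y^N$ for which $x$ has Jordan type $\la$ arises in this way from a unique $c$.
\end{propn}

The first two steps of the proof are a form of the quiver description of zastava spaces in \cite{FR}.

\begin{proof}
\emph{Step 1: graded data.} Let $V_l$ be the generalised $q^l$-eigenspace of $X$, and write $X=q^l(1+A_l)$ on $V_l$. Let $C_l:V_l\to V_{l-1}$ and $i_l\in V_l$ be the components of $Y$ and $i$, and put $j_l=-j(1+A_l)\in V_l^*$. The corresponding components of \eqref{cm} read
\begin{equation}\label{saw}
A_{l-1}C_l-C_lA_l=i_{l-1}j_l.
\end{equation}
For $k\neq l-1$, equation \eqref{cm} can be solved uniquely for the component $V_l\to V_k$ of $Y$, which is a linear combination of the maps $A_k^{s}i_kj_lA_l^{t}$. So quadruples of content $c$ are the same as data $(A_l,C_l,i_l,j_l)$ satisfying \eqref{saw} with $A_l$ nilpotent, and simplicity may be tested using the $A_l$ and $C_l$ alone. The same description applies to first-order deformations. We have
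\[W=\sum_lj_lg_l(A_l)i_l,\qquad\text{where } g_l=\frac{P(q^l(1+x))}{(q-1)(1+x)}\in\cO\]
has valuation $\Lambda_l$. By the method of Lagrange multipliers, a simple quadruple is critical if and only if there are maps $\xi_l:V_{l-1}\to V_l$ with
\begin{equation}\label{lag}
\begin{gathered}
\xi_lA_{l-1}=A_l\xi_l,\qquad \xi_li_{l-1}=g_l(A_l)i_l,\qquad j_{l+1}\xi_{l+1}=j_lg_l(A_l),\\
\xi_lC_l-C_{l+1}\xi_{l+1}=(g_l)_{A_l}(i_lj_l).
\end{gathered}
\end{equation}

\emph{Step 2: lattices.} Given $h_1,\dots,h_N\in\cO$, define $s=(s_l)\in K^N$ and $v_l\in V_l$ by $v_N=0$ and
\begin{equation}\label{path}
s_l=j_l(x-A_l)^{-1}v_l+h_l,\qquad v_{l-1}=C_lv_l+h_l(A_{l-1})i_{l-1}.
\end{equation}
Let $L$ be the set of all such $s$. Since $h_l$ is the regular part of $s_l$, the vectors $v_l=v_l(s)$ are determined by $s$. By \eqref{saw}, replacing each $h_l$ by $xh_l+j_lv_l$ replaces $s$ by $xs$ and $v_l$ by $A_lv_l$. So $L$ is an $\cO$-lattice. In terms of the standard basis $(\mathbf e_l)$ of $K^N$, it has the unitriangular basis
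\begin{equation}\label{basis}
\mathbf e_l+\sum_{k<l}\big(j_k(x-A_k)^{-1}C_{k+1}\cdots C_{l-1}i_{l-1}\big)\,\mathbf e_k.
\end{equation}
The projections onto the $V_l$ are polynomials in $X$. So the Laurent coefficients of the $k$th term of \eqref{basis} are moments $jui$, with $u$ of degree $l-k-1$ in $Y$. The same elements $u$ serve for all contents $c'\le c$.

Let $L_{\le l}$ and $L_{>l}$ consist of the elements of $L$ supported on the indicated coordinates. We claim that for simple data $v_l$ induces an isomorphism
\begin{equation}\label{state}
L/(L_{\le l}+L_{>l})\cong V_l.
\end{equation}
The spaces $v_l(L)$ form an invariant family containing the $i_l$, so $v_l$ is onto. The spaces $v_l(L_{>l})$ form an invariant family killed by the $j_l$, so they vanish; and clearly $v_l(L_{\le l})=0$. If $v_l(s)=0$, then the truncation $(0,\dots,0,s_{l+1},\dots,s_N)$ lies in $L$. This proves the claim.

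Conversely, given a lattice $L$ with a unitriangular basis, define $V_l$ and $v_l$ by \eqref{state}, and let $A_l$ be multiplication by $x$. Let $j_lv_l(s)$ be the residue of $s_l$. Let $i_{l-1}=v_{l-1}(s)$ for any $s\in L_{\le l}$ with $s_l=1$. Let $C_lv_l(s)=v_{l-1}(s)$, where $s$ is chosen in its class so that $s_l$ has zero regular part. These are well defined, because the $l$th coordinates of $L_{\le l}$ make up exactly $\cO$. Then \eqref{path} holds for all $s\in L$, and comparing it for $s$ and $xs$ gives \eqref{saw}. The lattice of these data contains $L$ and is unitriangular, so it equals $L$. The data are simple: each $v_l$ is onto, and if $v_l(s)$ belongs to an invariant family killed by the $j_k$, then the truncation of $s$ lies in $L$, so that $v_l(s)=0$. We have obtained a bijection between simple data and unitriangular lattices.

\emph{Step 3: critical points.} Identify $K^N$ with $K[y]/(y^N)$ by $\mathbf e_l=x^{\la_N}g_l\cdots g_{N-1}y^{l-1}$. Thus $\mathbf e_l$ is a unit multiple of $x^{\la_l}y^{l-1}$, and $(ys)_{l+1}=g_ls_l$. We show that simple data are critical if and only if $yL\subseteq L$.

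For $s\in L$, the polar and regular parts of $g_ls_l$ are
\[j_lg_l(A_l)(x-A_l)^{-1}v_l\qquad\text{and}\qquad j_l\,\frac{g_l(x)-g_l(A_l)}{x-A_l}\,v_l+g_lh_l.\]
Suppose maps $\xi_l$ satisfy the first equation in \eqref{lag}. Then $ys$ satisfies \eqref{path} with the vectors $\xi_lv_{l-1}$ in place of $v_l$ if and only if, for $0<l<N$,
\begin{gather*}
\big(j_{l+1}\xi_{l+1}-j_lg_l(A_l)\big)(x-A_l)^{-1}v_l=0,\\
\big(\xi_lC_l-C_{l+1}\xi_{l+1}-(g_l)_{A_l}(i_lj_l)\big)v_l=h_l(A_l)\big(g_l(A_l)i_l-\xi_li_{l-1}\big).
\end{gather*}
Since $v_l$ and $h_l$ can be prescribed independently, this holds for all $s$ precisely when \eqref{lag} holds. So critical data have $yL\subseteq L$. Conversely, if $yL\subseteq L$, then multiplication by $y$ induces such maps $\xi_l$ by \eqref{state}.

\emph{Step 4: ideals.} This step is Lazard's argument \cite{La}. Suppose $L$ is $y$-stable, with a basis $p_l=x^{\la_l}y^{l-1}+(\text{lower powers of }y)$. Then $yp_l-x^{\la_l-\la_{l+1}}p_{l+1}$ is an $\cO$-combination of $p_1,\dots,p_l$, so by induction $p_l\in x^{\la_l}\cO[y]$. The elements $x^{-\la_l}p_l$ form a basis of $\cO[y]/(y^N)$. Hence $L$ is an ideal, and $x$ has Jordan type $\la$ on the quotient. Conversely, any ideal of finite colength containing $y^N$ has a basis of this form for some partition, which must then be the Jordan type of $x$.

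Finally, suppose $y$ has Jordan type $\nu'$. Then $\nu_k$ is the least valuation of the coefficient of $y^{k-1}$ in an element of $L_{>k-1}$. By \eqref{state}, $c_l$ is the colength of $L_{>l}$ in the projection of $L$ onto the last $N-l$ coordinates. So $c_l=\sum_{k>l}(\nu_k-\la_k)=\sum_{k\le l}(\la_k-\nu_k)$, as required. The bijection is a morphism by \eqref{basis}.
\end{proof}

Step 4 also shows that $\cX(B)$ is closed in a Schubert cell of the Grassmannian of $\F[x,y]/(x^r,y^N)$, for $N\geq f_1$. So it is an affine cone, whose vertex is the monomial ideal generated by $y^N$ and the $x^{\la_l}y^{l-1}$.

\section{The double affine Hecke algebra}\label{daha}

\subsection{The positive part}

Let $n\ge1$. The double affine Hecke algebra $\bH$ is generated over $\F[\zeta^{\pm1}]$ by $R$ and a unit $\omega$, with relations
\begin{equation}\label{rel}
\omega T_{k+1}=T_k\omega,\quad \omega X_{k+1}=X_k\omega,\quad \omega X_1=\zeta X_n\omega,\quad \omega^2T_1=T_{n-1}\omega^2.
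\end{equation}
Put $Y_k=T_k\cdots T_{n-1}\,\omega\, T_1^{-1}\cdots T_{k-1}^{-1}$ and $\delta_X=\prod_{k\ne l}(X_k-X_l)(X_k-qX_l)$, and define $\delta_Y$ similarly. The following facts are standard \cite{Ch,Ob}, and do not depend on the characteristic.

\begin{itemize}
\item[(D1)] The $Y_k$ commute and have product $\Delta=\omega^n$. Also $T_kY_{k+1}T_k=Y_k$, and $T_k$ commutes with the other $Y_l$.
\item[(D2)] Multiplication gives bijections from $R\otimes\F[\zeta^{\pm1},Y^{\pm1}]$ and $\F[\zeta^{\pm1},Y^{\pm1}]\otimes R$ to $\bH$.
\item[(D3)] There is an anti-involution fixing $\zeta$ and the $T_k$, and exchanging $X_k$ with $Y_k^{-1}$.
\item[(D4)] $\bH$ embeds in the skew group algebra $\F(\zeta,X)\rtimes(\bbz^n\rtimes\Sn)$. At $\zeta=1$ this gives
\[R[\delta_X^{-1}]=\F[X^{\pm1},\delta_X^{-1}]\rtimes\Sn,\qquad \bH[\delta_X^{-1}]=\F[X^{\pm1},\delta_X^{-1}][\tau_1^{\pm1},\dots,\tau_n^{\pm1}]\rtimes\Sn,\]
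with $\omega$ equal to $\tau_n$ times an $n$-cycle.
\end{itemize}

Let $\bH^+$ be the subalgebra generated by $R$ and $\omega$, graded with $R$ in degree $0$ and $\omega$ in degree $2$. Let $R'$ and $R''$ be the subalgebras of $R$ obtained by omitting the generator $T_1$ and $T_{n-1}$ respectively. Then $\omega R'=R''\omega$, and
\begin{equation}\label{coset}
R=\sum_kR'\,T_1^{-1}\cdots T_{k-1}^{-1}=\sum_kT_k\cdots T_{n-1}R''.
\end{equation}
So $R\omega R=\sum RY_k=\sum Y_kR$. By (D2), suppressing the scalars $\zeta^{\pm1}$,
\begin{equation}\label{pbw}
\bH^+=R\otimes\F[Y_1,\dots,Y_n]=\F[Y_1,\dots,Y_n]\otimes R.
\end{equation}
This argument also shows that $\bH^+$ is presented over $R$ by the first three relations in \eqref{rel} together with $Y_kY_l=Y_lY_k$.

For a non-zero polynomial $g$, define
\[W_g=\sum_{k=1}^nT_k\cdots T_{n-1}\,\omega g(X_1)\,T_1^{-1}\cdots T_{k-1}^{-1}.\]
Elements of this kind occur as Hamiltonians in \cite{BEF,CF}.

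\begin{lemma}\label{comm}
$W_g$ commutes with the $T_k$ and with $Y_1g(X_1)$, and $[W_g,X_1]=(\zeta-1)X_1Y_1g(X_1)$.
\end{lemma}

\begin{proof}
The element $\omega g(X_1)$ is invertible in the skew group algebra and satisfies \eqref{rel}, so we may assume $g=1$. The first statement then follows from (D1). Applying (D3) to \eqref{rel} shows that $\varpi=T_{n-1}\cdots T_1X_1$ satisfies $Y_k\varpi=\varpi Y_{k+1}$ and $Y_n\varpi=\zeta\varpi Y_1$. So $[W_1,\varpi]=(\zeta-1)\varpi Y_1$, which gives the second.
\end{proof}

From now on $\zeta=1$ unless we say otherwise. Since $g(X_1)$ is not a zero divisor, each $W_g$ is central. We put $W=W_P$.

\subsection{The centre}

Let $Z$ be the centre of $\bH^+$; then $Z[\Delta^{-1}]$ is the centre of $\bH$. It follows from \eqref{rel} and (D3) that $Z$ contains $S_X=\F[X^{\pm1}]^{\Sn}$ and $S_Y=\F[Y]^{\Sn}$. By \eqref{pbw}, $\bH^+$ is free of finite rank over $Z_0=S_X\otimes S_Y$. So $Z$ is finite over $Z_0$, and it is a domain by (D4).

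The algebra $R^{\rm fin}$ is semisimple. Let $\ep$ be its idempotent for the character $T_k\mapsto-q^{-1/2}$, and $\ep'$ the corresponding idempotent for $T_2,\dots,T_{n-1}$. Then $\ep'$ commutes with $X_1$ and $Y_1$. The relations give $Y_1X_1=JX_1Y_1$, where $J=T_1\cdots T_{n-1}T_{n-1}\cdots T_1$ is a Jucys--Murphy element. The only simple $R^{\rm fin}$-modules not killed by $\ep'$ are labelled by $(1^n)$ and $(2,1^{n-2})$, and $J$ acts on their $\ep'$-parts by $q^{1-n}$ and $q$. Hence
\begin{equation}\label{rank}
(Y_1-qX_1Y_1X_1^{-1})\ep'=(1-q^n)\ep Y_1\ep'.
\end{equation}
We evaluate elements of $\mathsf F$ in $\bH^+$ by $X\mapsto X_1$ and $Y\mapsto Y_1$. Over $\mathbb C$, the first part of the next result is Oblomkov's theorem \cite{Ob}, and we use his construction.

\begin{propn}\label{centre}
\begin{enumerate}
\item $\bH$ is Morita equivalent to its centre, and $\Spec Z[\Delta^{-1}]\cong\cC_n$. Under this isomorphism $W_g=\tr(Yg(X))$, and the characteristic polynomials of $X$ and $Y$ are $\prod(t-X_k)$ and $\prod(t-Y_k)$.
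\item The moment $jui$ is an element $z_u$ of $Z$, characterised by
\[z_u\ep=(1-q^n)\ep Y_1u\ep=(Y_1-qX_1Y_1X_1^{-1})u\ep.\]
\item For each closed point $p\in\Spec Z$ there is a quadruple of size $n$ whose moments and characteristic polynomials are the values at $p$ of the $z_u$, $\prod(t-X_k)$ and $\prod(t-Y_k)$.
\end{enumerate}
\end{propn}

\begin{proof}
(1) By (D4), $\bH[\delta_X^{-1}]$ is an Azumaya algebra. Each of its simple modules $M$ restricts to an $R$-module induced from a character of $\F[X^{\pm1}]$, and the $n$ eigenspaces of $X_1$ on $M$ are induced $R'$-modules of the same kind. Such modules are regular over the finite Hecke algebras. So $\dim\ep M=1$, and $\ep'M$ meets each eigenspace in a line. By (D3), the same holds with $Y$ in place of $X$.

Let $U\subseteq\Spec Z[\Delta^{-1}]$ be the open set where $\delta_X\neq0$ or $\delta_Y\ne0$. Freeness over $Z_0[\Delta^{-1}]$ gives $\bH=\bH[\delta_X^{-1}]\cap\bH[\delta_Y^{-1}]$. So $Z[\Delta^{-1}]$ is the ring of functions on $U$, and the maps $Z[\Delta^{-1}]\to\ep\bH\ep$ and $\bH\to\End_Z(\bH\ep)$ are isomorphisms, because they are so over $U$.

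Over $U$, the module $\ep'\bH\ep$ is a vector bundle of rank $n$. By \eqref{rank} it carries a family of quadruples $(X_1,Y_1,\ep,(1-q^n)\ep Y_1)$. The resulting map from $U$ to the affine variety $\cC_n$ extends to $\Spec Z[\Delta^{-1}]$. The characteristic polynomials are as stated, by the first paragraph, so this map is finite. It is surjective by Lemma \ref{smooth}. Also $\ep W_g\ep=(1+q+\dots+q^{n-1})\ep Y_1g(X_1)\ep$, so that $W_g=(1-q)^{-1}jg(X)i=\tr(Yg(X))$.

In the notation of (D4), the central element $W_1$ has the form $\sum\alpha_k\tau_k$, with non-zero $\alpha_k\in\F(X)$ permuted by $\Sn$. The substitution $\omega\mapsto\omega g(X_1)$ is $\tau_k\mapsto g(X_k)\tau_k$, so $W_g=\sum g(X_k)\alpha_k\tau_k$. By Vandermonde's determinant, these elements and $S_X$ generate the field $\F(X,\tau)^{\Sn}$. So our finite map is birational, and it is an isomorphism since $\cC_n$ is smooth. Finally, $\bH\ep$ is projective over $Z_0[\Delta^{-1}]$. It is therefore a maximal Cohen--Macaulay module over the regular ring $Z[\Delta^{-1}]$, and hence a projective generator.

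(2) The ideal $R\ep R$ contains a power of $\delta_X$, since $\ep$ kills no simple $R[\delta_X^{-1}]$-module. So if $z$ is central in $\bH$ and $z\ep\in\bH^+$, then $\delta_X^mz\in\bH^+$ for some $m$. As $\bH/\bH^+$ is free over $S_X$, we get $z\in Z$. Thus $\ep\bH^+\ep=Z\ep$, and (2) follows from \eqref{rank}.

(3) Take a curve through $p$ on which $\Delta$ is not identically zero, and normalise it. This gives a discrete valuation ring $\cO_p$ with residue field $\F$ and a map $Z\to\cO_p$ centred at $p$. The quotient of $\ep'\bH^+\ep\otimes_Z\cO_p$ by its torsion is free of rank $n$, and it carries a quadruple as above. Now reduce modulo the maximal ideal.
\end{proof}

The derivations in the next lemma are those of a Poisson order \cite{BG}.

\begin{lemma}\label{der}
For each $u\in\mathsf F$, some derivation of $\bH^+$ sends $W$ to $z_{\partial u-Du}$.
\end{lemma}

\begin{proof}
Setting $\zeta=1+\hbar$ gives a flat deformation of $\bH^+$, by \eqref{pbw}. A lift $\tilde z$ of $z\in Z$ defines a derivation $\{z,-\}=\hbar^{-1}[\tilde z,-]$ of $\bH^+$. Lift $W$ by its defining formula. By Lemma \ref{comm}, $\{W,-\}$ kills $\ep$ and $Y_1P(X_1)$, and sends $X_1$ to $X_1Y_1P(X_1)$. So it sends $P(X_1)$ to $DP(X_1)$, and hence $Y_1$ to $-Y_1D$. Applying it to $z_u\ep=(1-q^n)\ep Y_1u\ep$ gives $\{W,z_u\}=z_{\partial u-Du}$. The derivation $-\{z_u,-\}$ is therefore as required.
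\end{proof}

\subsection{Passing from $n$ to $n-1$}

The following is similar to the construction of stable limits in \cite{IW}. We use subscripts to indicate the rank.

\begin{lemma}\label{res}
Suppose $n\ge2$, and put $Q=\bH_n^+/\omega\bH_n^+$. Left multiplication by $R_{n-1}$ and $Y_1,\dots,Y_{n-1}$ makes $Q$ into an $\bH_{n-1}^+$-module, and $Q\cong\bH^+_{n-1}\otimes_{R_{n-1}}R_n$. The elements $z_u$ of the two algebras act in the same way on $Q$, and hence so do the elements $W$.
\end{lemma}

\begin{proof}
By \eqref{rel}, $R''$ and $\omega'=T_{n-1}\omega$ preserve $\omega\bH^+_n$. The elements $Y_k$ formed from $\omega'$ in rank $n-1$ are our $Y_1,\dots,Y_{n-1}$, so they commute. The first two relations in \eqref{rel} hold for $\omega'$. The third holds on $Q$, since
\[\omega'X_1=T_{n-1}X_n\omega=X_{n-1}\omega'+(q^{1/2}-q^{-1/2})\omega X_1.\]
So $\bH^+_{n-1}$ acts. The isomorphism follows from \eqref{pbw}, because $\omega\bH_n^+=Y_n\bH_n^+$.

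The two elements $z_u$ agree on the class of $\ep_n$, by Proposition \ref{centre}(2). Their difference commutes with right multiplication and with $X_1,\dots,X_{n-1}$. It also commutes with $X_n$, since $X_1\cdots X_n$ is central. So it kills the image of $\F[X^{\pm1}]\ep_n\bH_n^+=R\ep_n\bH_n^+$, which contains $\delta_X^mQ$ for some $m$. As $Q$ is free over $S_X$, the difference is zero.
\end{proof}

\section{Factorisations}\label{fact}

\subsection{Resolutions}

\begin{lemma}\label{gldim}
$R$ has finite global dimension, and every finitely generated graded $\bH^+$-module has finite projective dimension.
\end{lemma}

\begin{proof}
Suppose $G=G_0\otimes\F[t_1,\dots,t_n]=\F[t_1,\dots,t_n]\otimes G_0$ is a noetherian graded ring, where the $t_k$ have positive degree and $G_0$ has finite global dimension. The Koszul complex gives $\Tor^G_m(G_0,-)=0$ for $m>n$. So after a bounded number of steps any graded syzygy $M$ has $\Tor_1^G(G_0,M)=0$ and $G_0\otimes_GM$ projective. Then $M$ is projective by the graded Nakayama lemma. Thus $G$ has finite graded global dimension, and so finite global dimension.

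Apply this first to $R^{\rm fin}\otimes\F[X_1,\dots,X_n]$, of which $R$ is a central localisation, and then to $\bH^+$.
\end{proof}

A \emph{factorisation} is a graded module $\cF=\bH^+\otimes_R\ol\cF$ with an endomorphism $d$ of degree $1$ such that $d^2=W$. Here $\ol\cF$ is a graded projective $R$-module lying in finitely many degrees. We call $\cF$ \emph{finite} if it is finitely generated. The map $d$ makes $\ol\cF=\cF/\sum Y_k\cF$ into a complex. The module homomorphisms between two factorisations form a complex $\Hom(\cF,\cG)$ of $Z$-modules, and the homotopy category is triangulated.

Suppose $M$ is a finitely generated graded $\bH^+$-module killed by $W$, and let $(F_\bullet,\sigma_0)$ be a finite graded projective resolution. There are maps $\sigma_m:F_k\to F_{k+2m-1}$ of degree $2m$ with $(\sum_{m\ge0}\sigma_m)^2=W$; this is \cite[Theorem 7.1]{Ei}, whose proof needs only that $W$ is central. Lowering the degrees in $F_k$ by $k$, we obtain a finite factorisation $\cF_M$. Over a commutative ring in which $W$ is not a zero divisor, the reduction modulo $W$ of such a factorisation agrees in high degrees with a projective resolution of $M$ over the quotient ring \cite[Theorem 7.2]{Ei}.

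Apply this construction to the Koszul resolution of $R=\bH^+/\sum\bH^+Y_k$, with basis $\kappa_I$ for $I\subseteq\{1,\dots,n\}$. Shift so that $\kappa_I$ has degree $|I|-n$, call the result $\cK$, and put $\kappa=\kappa_{\{1,\dots,n\}}$. For degree reasons $\sigma_m=0$ for $m\ge2$, and $\sigma_1$ has coefficients in $R$. The complex $\ol\cK$ plays the part of the dg resolutions of cyclotomic algebras in \cite{MaV}.

\begin{lemma}\label{kos}
\begin{enumerate}
\item Evaluation at $\kappa$ is a quasi-isomorphism $\Hom(\cK,\cF)\to\ol\cF$, for any factorisation $\cF$.
\item The cohomology of $\ol\cK$ is $\cH_n$, in degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Evaluation is a chain map, since $d\kappa\in\sum Y_k\cK$. Write $\cF=\F[Y]\otimes\ol\cF$. A map which sends $\kappa_I$ to an element of degree $m$ in the $Y_k$, and kills the other basis elements, is given \emph{level} $m-|I|$. The differential does not lower the level, and in each cohomological degree only finitely many levels occur. The associated graded complex is the tensor product of $\ol\cF$ with the Koszul complex of $\F[Y]$. It is acyclic except at level $-n$, where it is $\ol\cF$.

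(2) We have $W=\sum Y_k\rho_k$, where $\rho_k=T_{k-1}\cdots T_1P(X_1)T_1^{-1}\cdots T_{k-1}^{-1}$. By \eqref{pbw}, the equation $\sigma_1\sigma_0\kappa=W\kappa$ forces the last differential of $\ol\cK$ to have entries $\pm\rho_k$. Since $P(X_1)$ commutes with $R'$, \eqref{coset} gives $\sum R\rho_k=RP(X_1)R$. So $H^0(\ol\cK)=\cH_n$.

By (1), $H^*(\ol\cK)$ is isomorphic to the $S_X$-algebra $H^*(\End\cK)$. An ideal of finite codimension in $S_X$ kills the identity of this algebra, and so kills all of it. Thus $\ol\cK$ is a complex of finitely generated free $S_X$-modules in degrees $-n,\dots,0$, with cohomology of finite length. As $S_X$ is regular of dimension $n$, the acyclicity lemma \cite{PS} shows that it is exact in negative degrees.
\end{proof}

\subsection{The derived category}

Put $\cE=\End\cK$. By Lemma \ref{kos}, the cohomology of this dg algebra is $\End_R(\cH_n)=\cH_n^{\rm op}$, in degree $0$. So truncation identifies the derived category of right dg $\cE$-modules with $D(\cH_n)$, and $\HH^*(\cE)$ with $\HH^*(\cH_n)$. The elements of $Z$ are central cocycles in $\cE$. We obtain a homomorphism of graded algebras $Z\to\HH^{\rm ev}(\cH_n)$, extending the natural map on $S_X$, and a $Z$-linear functor $\Psi=\Hom(\cK,-)$ from the homotopy category of factorisations to $D(\cH_n)$. By Lemma \ref{kos}, $H^*(\Psi\cF)\cong H^*(\ol\cF)$ as $\cH_n$-modules.

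\begin{propn}\label{equiv}
The functor $\Psi$ is fully faithful, and it identifies the finite factorisations with the bounded derived category of finite-dimensional $\cH_n$-modules.
\end{propn}

\begin{proof}
Fix $\cG$. The map induced by $\Psi$ on morphisms $\cF\to\cG$ is bijective when $\cF$ is a shift of a direct sum of copies of $\cK$. It is therefore bijective when $\cF$ is built from such objects by finitely many cones. For general $\cF$, kill the top cohomology of $\Psi\cF$ repeatedly. This gives a triangle $\cF_1\to\cF\to\cF_2\to\cF_1[1]$, in which $\cF_1$ is built in this way and $H^*(\ol\cF_2)$ lies in degrees as negative as we please.

There are then no non-zero maps from $\Psi\cF_2$ to $\Psi\cG$ or $\Psi\cG[1]$. The same holds before applying $\Psi$. Indeed, $\Hom(\cF_2,\cG)$ has a filtration, finite in each degree, with quotients $\Hom_R(\ol\cF_2,(\bH^+)^{2m}\otimes_R\ol\cG)$, where $(\bH^+)^{2m}$ is the part of degree $2m\geq0$. These have no cohomology in degrees $\le1$, since the bounded complex of projectives $\ol\cF_2$ is homotopy equivalent to one lying in very negative degrees. So $\Psi$ is fully faithful.

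If $\cF$ is finite, then $H^*(\ol\cF)$ is finitely generated over $R$, and so is finite-dimensional. Conversely, let $M$ be a finite-dimensional $\cH_n$-module, with a finite projective resolution $F_\bullet$ over $R$. The central element $W=\sum Y_k\rho_k$ kills $\bH^+\otimes_RM$. The resolution $\bH^+\otimes_RF_\bullet$ of this module gives a finite factorisation with $\ol\cF=F_\bullet$, so that $\Psi\cF\cong M$. These modules generate the bounded derived category.
\end{proof}

For finite factorisations, $\Hom(\cF,\cG)$ is a finite $Z$-module. So $\Ext^*_{\cH_n}(M,N)$ is finite over $Z$ for all finite-dimensional $M,N$, and the last paragraph of \S\ref{var} applies.

\section{The variety of a core block}\label{last}

\subsection{Supports and critical points}

Suppose $c_l=0$ for $l\le0$. Let $\Sigma(c)\subseteq\Spec Z$ be the support of $\Ext^*(S,S)$, where $S$ is the sum of the simple modules of content $c$. This is a closed cone, which is empty if there is no block of content $c$. If there is such a block $B$, then $V(B)\to\Sigma(c)$ is finite and surjective. We take $\Sigma(0)$ to be a point.

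For $p\in\Sigma(c)$, let $\pi(p)$ be the simple part of the quadruple in Proposition \ref{centre}(3). It has moments $z_u(p)$, and its content is at most $c$. If $\pi(p)=0$ then $Y$ is nilpotent, which determines the image of $p$ in $\Spec Z_0$. Hence
\begin{equation}\label{fin}
\text{only finitely many $p\in\Sigma(c)$ have $\pi(p)=0$.}
\end{equation}

\begin{propn}\label{supp}
\begin{enumerate}
\item $\pi(\Sigma(c))\subseteq\bigcup_{c'\le c}\Crit(c')$.
\item $\Crit(c)\subseteq\pi(\Sigma(c))$.
\item Suppose $c$ is the content of a block with $\theta_l<0$, and $c^+$ is obtained by increasing $c_l$ by one. Then $\pi(\Sigma(c))\subseteq\pi(\Sigma(c^+))$.
\end{enumerate}
\end{propn}

\begin{proof}
We may assume $c\ne0$, since the vertex of any non-empty $\Sigma(c^+)$ has simple part zero.

(1) Let $\mathfrak d$ be a derivation of $\bH^+$, and $\cF$ a finite factorisation. Since $\cF$ is projective, it has a linear endomorphism $\nabla$ with $\nabla(hm)=\mathfrak d(h)m+h\nabla(m)$. Then $[\nabla,d]$ is $\bH^+$-linear, and
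\[d[\nabla,d]+[\nabla,d]d=[\nabla,d^2]=\mathfrak d(W).\]
So $\mathfrak d(W)$ kills all $\Ext$ groups, by Proposition \ref{equiv}. By Lemma \ref{der}, each $z_{\partial u-Du}$ vanishes on $\Sigma(c)$. Now apply Lemma \ref{stat}.

(2) Regard $p\in\Crit(c)$ as a point of $\Spec Z[\Delta^{-1}]$, and suppose $p\notin\Sigma(c)$. Then $p$ lies in the support of no block of $\cH_n$. So some homogeneous $z\in Z$ with $z(p)\neq0$ kills all $\Ext$ groups between simple modules. By Proposition \ref{equiv}, $z$ is nilpotent up to homotopy on every finite factorisation.

Let $\mathfrak p\subset Z$ be the ideal of the closure of the orbit of $p$ under rescaling $Y$ and $j$. The function $W$ has weight one for this action and is critical at $p$, so $W\in\mathfrak p$. Put $M=\bH^+/\mathfrak p\bH^+$, and let $E$ be the simple $\bH$-module at $p$. Localise at $p$ and apply the Morita equivalence of Proposition \ref{centre}. Then $M$ becomes a non-zero free module over $Z_p/\mathfrak pZ_p$, and $E$ becomes the residue field.

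The ring $Z_p/\mathfrak pZ_p$ is a discrete valuation ring, since the orbit is a smooth curve. If it had finite projective dimension over $Z_p/(W)$, then so would the residue field. But $Z_p/(W)$ is singular, because $p$ is critical. Hence $\Hom(\cF_M,E)$, which computes the high $\Ext$ groups from $M$ to $E$ over $Z_p/(W)$, has non-zero cohomology. The element $z$ acts invertibly on it, a contradiction.

(3) By (B2), the sum $S$ of the simple modules of content $c$ is a summand of the restriction of a module $M$ of content $c^+$. Write $M=\Psi\cF$. By Lemma \ref{res}, $Q\otimes_{\bH^+}\cF$ is a factorisation for the smaller algebra; here we use that $R_{n+1}$ is free over $R_n$. Its associated complex is the restriction of $\ol\cF$, so it corresponds under $\Psi$ to the restriction of $M$.

Suppose a homogeneous polynomial in the $z_u$ vanishes on $\Sigma(c^+)$. Then it is nilpotent up to homotopy on $\cF$, and so on $Q\otimes_{\bH^+}\cF$ by Lemma \ref{res}. Hence it is nilpotent on $S$, and it vanishes on $\Sigma(c)$. So for $p\in\Sigma(c)$, the rule $z_u\mapsto z_u(p)$ defines a character of the subalgebra of $\F[\Sigma(c^+)]$ generated by the $z_u$. By \eqref{fin} and the graded Nakayama lemma, $\F[\Sigma(c^+)]$ is finite over this subalgebra. The character therefore extends to a point $p^+\in\Sigma(c^+)$, and $\pi(p^+)=\pi(p)$.
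\end{proof}

\subsection{Negative hubs}

\begin{propn}\label{neg}
Theorem \ref{main} holds when $q$ is not a root of unity and $B$ has negative hub.
\end{propn}

\begin{proof}
Translating the $a_k$ only rescales the $X_k$, so we may adopt the normalisation of \S\ref{defX}. Let $B$ have content $c$ and hub $\theta$. We have seen that (Fg) holds. We claim that
\begin{equation}\label{all}
\pi(\Sigma(c))=\bigcup_{c'\le c}\Crit(c').
\end{equation}
Suppose $c'\le c$ is the content of a block with hub $\theta'$, and that $\gamma=c-c'$ is non-zero. Then
\[\sum_l\gamma_l\theta'_l=\sum_l\gamma_l\theta_l-\sum_l(\gamma_l-\gamma_{l-1})^2<0.\]
So there is an $l$ with $\gamma_l>0$ and $\theta'_l<0$. Repeated use of Proposition \ref{supp}(3) gives $\pi(\Sigma(c'))\subseteq\pi(\Sigma(c))$. The other two parts of that proposition now give \eqref{all}.

Apply Proposition \ref{ideals} with $\la=b'$ and $N\ge f_1$. The condition $c'\le c$ says that $\nu\trianglerighteq f'$, that is, $\nu'\trianglelefteq f$. So the right-hand side of \eqref{all} is in bijection with $\cX(B)$, and we have a surjection $\Sigma(c)\to\cX(B)$. The coefficients in the $k$th term of \eqref{basis} are elements $z_u\in Z$ of degree $2(l-k)$, so this surjection is an equivariant morphism of affine cones. The preimage of the vertex is finite by \eqref{fin}, so the morphism is finite by the graded Nakayama lemma. It remains to compose with $V(B)\to\Sigma(c)$.
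\end{proof}

\subsection{Arbitrary core blocks}\label{arb}

Now we allow any $e$.

\begin{proof}[Proof of Theorem \ref{main}]
A derived equivalence preserves Hochschild cohomology together with its action on the bounded derived category. So it preserves both (Fg) and $V(B)$. By (B1)--(B3) and \S\ref{defX}, we may therefore replace $B$ by the cyclotomic quiver Hecke algebra over $\F$ with $e=\infty$ and data $b,f$.

Let $\F'$ be an algebraically closed field properly containing $\F$. By (B1), $B\otimes\F'$ is a block of an Ariki--Koike algebra whose parameter is not a root of unity, so Proposition \ref{neg} applies to it. Hochschild cohomology, $\Ext$ groups and $\cX(B)$ commute with extension of scalars, and (Fg) descends to $\F$. The finite surjective equivariant morphism over $\F'$ is defined, with these properties, over a finitely generated $\F$-subalgebra of $\F'$. Specialising at an $\F$-point of this subalgebra completes the proof.
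\end{proof}

\subsection{Weight and complexity}

The weight enters when we exchange $x$ and $y$. Recall the integers $m_l$ from \eqref{wt}.

\begin{cory}
Suppose $B$ is a core block. Then $\cx(B)\le w(B)$. Equality holds if $f_l-f_{l+1}\ge2m_l$ for $1\le l<r$, and in particular whenever $r=2$.
\end{cory}

\begin{proof}
We may enlarge $\F$, so that Section \ref{quad} applies. Suppose $\mu\trianglelefteq f$ and $\cJ(b',\mu)\cong\cJ(\mu,b')$ is non-empty. Apply Proposition \ref{ideals} with $\la=\mu$ and $\nu=b$. It shows that this variety has the dimension of a critical locus with content $\tilde c_l=\sum_{k\le l}(\mu_k-b_k)\le m_l$. By Lemma \ref{smooth} and \eqref{wt}, this dimension is at most $w(B)$.

Now take $\mu=f$, so that $\dim V_l=m_l$ and $g_l$ has valuation $f_l-f_{l+1}$. Under the stated condition $g_l(A_l)$ and $(g_l)_{A_l}$ vanish, so \eqref{lag} holds with every $\xi_l=0$. Thus every point of $\cC_{w(B)}$ with content $\tilde c$ is critical. These points form a variety of dimension $w(B)$, since by Proposition \ref{centre} the map $\cC_n\to\Spec Z_0[\Delta^{-1}]$ is finite and surjective. If $r=2$, then $f_1-f_2=b_1-b_2+2m_1$, so the condition holds.
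\end{proof}

\begin{eg}
Take $b=(1^r)$ and $f=(r,0,\dots,0)$. Then $\cX(B)$ consists of the ideals $(x^r,\,y-g)$ with $g\in x\F[x]/(x^r)$. So $\cx(B)=r-1$, whereas $w(B)=\binom r2$.
\end{eg}

\begin{cory}
Suppose $e\ge4$, $r=6$ and $a_1=\dots=a_6$. Let $B$ be the block of $\cH_{12}$ containing the multipartition with three components equal to $(2,2)$ and three empty components. Then $B$ is a core block of weight $18$, and
\[\cx(B)=\begin{cases}7&(\operatorname{char}\F=2)\\6&(\operatorname{char}\F\ne2).\end{cases}\]
\end{cory}

\begin{proof}
Take each $a_k=2$. Then $(c_1,c_2,c_3)=(3,6,3)$ and all other $c_l$ vanish. Contents with the same hub differ by a constant, so $B$ is a core block. Its hub is negative, with $b=(2^6)$ and $f=(4,4,4,0,0,0)$, and \eqref{wt} gives $w(B)=18$.

The ideals for which $x$ has Jordan type $(6,6)$ are $I=(x^6,\,y^2-uy+v)$, where $u=\sum u_kx^k$ and $v=\sum v_kx^k$ lie in $x\F[x]/(x^6)$. The Jordan type of $y$ is dominated by $f$ if and only if $y^4\in I$, that is,
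\[u(u^2-2v)=0=v(u^2-v)\qquad\text{in }\F[x]/(x^6).\]
If $u_1\ne0$, the first equation gives $u^2\equiv2v\pmod{x^5}$; then $v(u^2-v)$ has valuation $4$, which is impossible. So $u_1=0$. The second equation is now equivalent to $v_1=v_2=0$, and the first reduces to $2u_2v_3=0$. Thus $\cX(B)$ is the zero set of $2u_2v_3$ in the affine space with coordinates $u_2,\dots,u_5,v_3,v_4,v_5$, and the result follows from Theorem \ref{main}.
\end{proof}

\end{document}
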